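\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{mcorollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{othertheorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\cond}{\mathcal{C}}
\newcommand{\cyc}{\langle g\rangle}
\newcommand{\cosets}{\langle g\rangle\backslash\Gamma}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{Lengths, conductances and convergence of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\abstractname}{Résumé}
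\begin{abstract}
On exprime les longueurs de translation d'un groupe kleinéen géométriquement fini de covolume infini comme des résistances électriques, définies par son bord conforme et son type topologique. On en déduit une condition nécessaire et suffisante de convergence algébrique, valable aussi lorsque le bord est compressible.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We express every translation length of a geometrically finite Kleinian group of infinite covolume as an electrical resistance, defined from the conformal boundary and the topology alone. A triangulation of the boundary then determines the whole length spectrum up to a factor which does not depend on the $3$-manifold. This gives a necessary and sufficient condition for a sequence of quasi-conformal deformations to have an algebraically convergent subsequence, including the case of compressible boundary, and it gives the lengths in the limit. We also recover the uniformisation of a convex cocompact group from the periods of finite coverings of its boundary.
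\end{abstract}

\section{Introduction}

The quasi-conformal deformations of a geometrically finite Kleinian group are parametrised by the Teichm\"uller space of its conformal boundary. The parametrisation comes from solving a Beltrami equation, and it says little about what happens when the parameter goes to infinity. Ohshika \cite{Oh} singles out the resulting problem: given a sequence of parameters, decide whether the groups converge, and identify the limit when they do.

For quasi-Fuchsian groups much is known. Thurston's double limit theorem \cite{Th} gives convergence when the two conformal structures tend to laminations which bind the surface. The examples of Anderson--Canary \cite{AC} show that convergence can also depend on an exact matching of twisting numbers. Ito \cite{It} settled the case of the once-punctured torus, Ohshika \cite{Oh} proved divergence theorems in higher genus, and Brock--Bromberg--Canary--Lecuire \cite{BBCL} found a complete criterion for surface groups in terms of subsurface projections. The last two papers rely on the model manifolds of Minsky \cite{Mi} and Brock--Canary--Minsky \cite{BCM}.

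When the boundary is compressible, there are sufficient conditions due to Kleineidam--Souto \cite{KS} and Kim--Lecuire--Ohshika \cite{KLO}; see the survey \cite{Le}. As far as we know, no necessary and sufficient condition is available, even for Schottky groups. One obstacle is that uniform model manifolds are known only under extra hypotheses, as in \cite{BMNS}. There is also a more basic one. Suppose that Schottky representations $\rho_n$ of $\langle a_1,a_2,b\rangle$ converge, and let $w_n$ be arbitrary words in $a_1,a_2$. The automorphism $b\mapsto bw_n$ is induced by a homeomorphism of the handlebody, and the re-marked sequence is bounded exactly when $\{\rho_n(w_n)\}$ is bounded. A complete criterion must therefore control the sizes of arbitrary words.

We obtain such control from an exact formula. Let $\Gamma$ be the fundamental group of the $3$-manifold, and let $\tilde X$ be the preimage of the conformal boundary $X$ in the universal cover. For $g\in\Gamma$, consider the functions on $\tilde X$ which increase by $1$ under $g$ and whose oscillations are square summable over $\cosets$. Theorem \ref{exact} says that their least Dirichlet energy is $2\pi$ divided by the translation length of $g$. The summability condition is what couples the different components of $\tilde X$. If it is dropped for a quasi-Fuchsian group, only Bers' inequality \cite{Be} remains.

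Dirichlet energy can be discretised at a cost which is purely local. Hence a triangulation of $X$, for instance one read off from a shortest marking and the lengths of its base curves, determines all the translation lengths up to a bounded factor (Theorem \ref{combinatorial}). There is no additive error, and the factor depends neither on the element nor on the $3$-manifold. The convergence criterion follows (Theorem \ref{criterion}): a subsequence converges if and only if finitely many resistances stay bounded along some subsequence. The resistances also give the rate of divergence and the lengths in the limit. For a Schottky group whose boundary is generated by short loops, the network is simply a Cayley graph of the free group, and its resistances are computable algebraic numbers (Theorem \ref{Schottky}). Finally, Theorem \ref{tower} shows that the uniformising coordinate of a convex cocompact group is a limit of classical constructions on finite coverings of $X$.

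We should say what is not achieved. The criterion is expressed by resistances and not by subsurface projections, and estimating the resistances of a given sequence may be hard. In particular, we do not rederive the double limit theorem from it, and we do not construct a bi-Lipschitz model manifold.

The proofs use neither hierarchies nor geometric limits. Theorem \ref{exact} combines the length--area argument behind Bers' inequality with Stokes' theorem on a complete manifold, in the manner of Gaffney \cite{Ga}. For Schottky groups it is closely related to the theory of removable sets of Ahlfors--Beurling \cite{AB}. Relating summable cocycles to functions at infinity is an idea from Bourdon--Pajot \cite{BP}. Discrete moduli were brought to Kleinian groups by Cannon \cite{Ca}, and our discretisation is the usual one, as in Kanai \cite{Kan}. Theorem \ref{tower} is an analogue for Kleinian groups of Kazhdan's theorem on Bergman kernels \cite{Kaz,Mc}. L\"uck's approximation theorem was applied to such questions by Baik--Shokrieh--Wu \cite{BSW}.

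\section{Preliminaries}

\subsection{Generalities}\label{generalities}
All Kleinian groups are torsion free and non-elementary. We write $\Omega$ and $\Lambda$ for the domain of discontinuity and the limit set.

Let $(M,P)$ be a compact oriented pared $3$-manifold which is uniformised by a geometrically finite group. Put $\Gamma=\pi_1(M)$ and $\Sigma=\partial M\setminus P$, and assume that $\Sigma\neq\emptyset$. The surface $\Sigma$ may be disconnected or compressible. By the Ahlfors--Bers theory (see \cite{Ma}), each $X\in\teich(\Sigma)$ determines, up to conjugacy, a geometrically finite faithful representation $\rho_X\colon\Gamma\to\PSL_2\CC$. It is induced by an orientation-preserving homeomorphism
\[
M\setminus P\longrightarrow(\HH\cup\Omega)/\rho_X(\Gamma)
\]
which is conformal on $(\Sigma,X)$. We regard $\rho_X$ as a point of the space $AH(M)$ of conjugacy classes of discrete faithful representations, with the algebraic topology.

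We call $g\in\Gamma$ \emph{loxodromic} if it is non-trivial and not conjugate into $P$. The real translation length of $\rho_X(g)$ is denoted by $\ell_X(g)$.

Geometric finiteness means that $(\HH\cup\Omega)/\rho_X(\Gamma)$ becomes compact after removing finitely many disjoint \emph{standard cusp regions}, which can be chosen to miss any given compact set \cite{Ma,Bo}. In upper half-space coordinates $(z,t)$ with the parabolic point at $\infty$, a lift of such a region has the form $\{t>h\}$ in rank two. In rank one, with generator $z\mapsto z+1$, it has the form $\{(\operatorname{Im}z)^2+t^2>h^2\}$.

\subsection{Potentials and conductances}
Let $\tilde X$ be the preimage of $\Sigma$ in the universal cover of $M$, with the conformal structure and the hyperbolic metric lifted from $X$. For a locally Lipschitz function $f\colon\tilde X\to\RR$ and a compact set $K\subset\tilde X$, put
\[
[f]_K=\max_Kf-\min_Kf+\operatorname*{ess\,sup}_K|df|.
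\]
We emphasise that $K$ may meet several components of $\tilde X$.

\begin{definition}
Let $g\in\Gamma$ be loxodromic. A \emph{$g$-potential} is a locally Lipschitz function $f\colon\tilde X\to\RR$ with $f\circ g=f+1$ such that
\[
\sum_{\gamma\in\cosets}[f\circ\gamma]_K^2<\infty
\]
for every compact $K\subset\tilde X$. The \emph{conductance} of $g$ is
\[
\cond_X(g)=\inf\Bigl\{\int_{\tilde X/\cyc}|df|^2\ :\ f\text{ is a $g$-potential}\Bigr\},
\]
and its \emph{resistance} is $R_X(g)=1/\cond_X(g)$. If $g$ is not loxodromic, we put $R_X(g)=0$.
\end{definition}

The definition involves only the Riemann surface $\tilde X$ and the action of $\Gamma$ on it. It makes no reference to $\rho_X$.

\subsection{Triangulations and networks}\label{triangulations}
A locally finite simplicial triangulation $T$ of $\Sigma$ defines a metric in which each triangle is equilateral with side $1$. We call $T$ a \emph{$\kappa$-triangulation of $X$} if this metric is locally $\kappa$-bi-Lipschitz to some smooth Riemannian metric in the conformal class $X$. Comparing the areas of small discs about a vertex, we see that the valences of $T$ are bounded in terms of $\kappa$.

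There is a standard way to obtain such a triangulation, with $\kappa$ depending only on the topological types of the components of $\Sigma$. Take a pants decomposition whose lengths are bounded by the Bers constant, and remove the standard collars and cusp neighbourhoods. Each remaining piece is uniformly bi-Lipschitz to a fixed triangulated pair of pants. The collar of a curve of length $l$ is conformally a flat cylinder of modulus comparable to $1/l$. We triangulate it by $\lceil1/l\rceil$ identical layers, and a cusp neighbourhood by infinitely many. The pieces are glued with the twisting prescribed by shortest transversals. The result depends only on the marking and on the integers $\lceil1/l\rceil$.

Let $\tilde T$ be the lift of $T$ to $\tilde X$. A \emph{discrete $g$-potential} is a real function $u$ on the vertices of $\tilde T$ with $u\circ g=u+1$ such that
\begin{equation}\label{summable}
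\sum_{\gamma\in\cosets}|u(\gamma v)-u(\gamma w)|^2<\infty
\quad\text{for every pair of vertices $v,w$.}
\end{equation}
Its \emph{energy} is the sum of $|u(v)-u(w)|^2$ over the edges $vw$ of $\tilde T$ modulo $\cyc$. We denote the infimum of the energies by $\cond_T(g)$, and define $R_T(g)$ as before. If $\tilde T$ is connected, as it is for a handlebody with $P=\emptyset$, then \eqref{summable} follows from finiteness of the energy.

\subsection{Two known results}
For a representation $\rho$ and a finite set $A\subset\Gamma$, put
\[
D(\rho,A)=\inf_{x\in\HH}\max_{a\in A}d(x,\rho(a)x).
\]
The following is the geometric Bochi inequality for $\HH$.

\begin{othertheorem}[Breuillard--Fujiwara \cite{BF}]\label{Bochi}
There is an absolute constant $C_0$ such that $\lambda\leq D(\rho,A)\leq\lambda+C_0$, where $\lambda$ is the maximum of the numbers $\ell(\rho(a))$ and $\ell(\rho(ab))/2$ for $a,b\in A$, and $\ell$ denotes translation length.
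\end{othertheorem}

A \emph{tower} is a decreasing sequence of finite-index normal subgroups $\Gamma_n$ of $\Gamma$ with trivial intersection.

\begin{othertheorem}[L\"uck \cite{Lu}]\label{Luck}
Let $M$ be a finite complex with fundamental group $\Gamma$, and let $M_n$ be the coverings associated with a tower. Then $b_1(M_n)/[\Gamma:\Gamma_n]$ converges to the first $L^2$-Betti number of $M$.
\end{othertheorem}

\section{The main results}

Throughout this section, $(M,P)$ is as in \S\ref{generalities}.

\subsection{Length formulae}

\begin{theorem}\label{exact}
For every $X\in\teich(\Sigma)$ and every $g\in\Gamma$,
\[
\ell_X(g)=2\pi R_X(g).
\]
\end{theorem}

\begin{theorem}\label{combinatorial}
For every $\kappa\geq1$ there is a constant $C$, depending only on $\kappa$, with the following property. For every $(M,P)$, every $X\in\teich(\Sigma)$, every $\kappa$-triangulation $T$ of $X$ and every $g\in\Gamma$,
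\[
C^{-1}R_T(g)\leq\ell_X(g)\leq C\,R_T(g).
\]
\end{theorem}

\subsection{Convergence and divergence}
For a finite set $A\subset\Gamma$, let $R_X(A)$ be the maximum of the numbers $R_X(a)$ and $R_X(ab)/2$ for $a,b\in A$. Define $R_T(A)$ in the same way.

\begin{theorem}\label{criterion}
Let $A$ be a finite generating set of $\Gamma$. Let $\{X_n\}$ be a sequence in $\teich(\Sigma)$, and let $T_n$ be a $\kappa$-triangulation of $X_n$, with $\kappa$ fixed. The following are equivalent.
\begin{enumerate}
\item $\{\rho_{X_n}\}$ has a subsequence which converges in $AH(M)$.
\item $\liminf R_{X_n}(A)<\infty$.
\item $\liminf R_{T_n}(A)<\infty$.
\end{enumerate}
More precisely, with the absolute constant $C_0$,
\[
0\leq D(\rho_{X_n},A)-2\pi R_{X_n}(A)\leq C_0.
\]
If $\{\rho_{X_n}\}$ converges to $\rho$, then $\rho(g)$ has translation length $2\pi\lim R_{X_n}(g)$. In particular, for $g\neq1$, the element $\rho(g)$ is parabolic if and only if $R_{T_n}(g)\to0$.
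\end{theorem}

By marked length rigidity \cite{Ki}, these lengths determine the limit up to conjugation by an isometry of $\HH$.

\subsection{Schottky groups}
For a finite generating set $A$ of a free group $F$ and for $g\neq1$, put
\[
\cond_A(g)=\inf\Bigl\{\sum_{\gamma\in\cyc\backslash F}\ \sum_{a\in A}|u(\gamma a)-u(\gamma)|^2\ :\ u\colon F\to\RR,\ u(g\gamma)=u(\gamma)+1\Bigr\}.
\]
When $A$ is a basis, $1/\cond_A(g)$ is the cyclically reduced length of $g$.

\begin{theorem}\label{Schottky}
Let $M$ be a handlebody of genus $r\geq2$ with $P=\emptyset$, and let $F=\pi_1(M)$. Suppose that $\pi_1(X,x)$ is generated by a set $B$ of classes of loops of hyperbolic length at most $L$, and let $A$ be the image of $B$ in $F$. Then
\[
C^{-1}\leq\ell_X(g)\,\cond_A(g)\leq C\qquad\text{for every $g\neq1$,}
\]
where $C$ depends only on $r$ and $L$. The number $\cond_A(g)$ is algebraic, and there is an algorithm which computes it from $A$ and $g$.
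\end{theorem}

\begin{mcorollary}\label{monotone}
Let $(X,A)$ and $(X',A')$ both be as in Theorem \ref{Schottky}. Suppose that each element of $A'$ is a product of at most $k$ elements of $A\cup A^{-1}$. Then $\ell_X(g)\leq Ck^2\ell_{X'}(g)$ for every $g\in F$, where $C$ depends only on $r$ and $L$.
\end{mcorollary}

No bound is assumed on the lengths of the elements of $A$ as words in $A'$.

\subsection{Finite coverings}
Suppose that $P=\emptyset$. Let $\{\Gamma_n\}$ be a tower, $M_n$ the corresponding covering of $M$, and $X_n=\tilde X/\Gamma_n$ its boundary.

The image $\mathcal L_n$ of $H^1(M_n;\CC)$ in $H^1(X_n;\CC)$ is Lagrangian and invariant under complex conjugation. It is therefore complementary to the space of holomorphic differentials. Given a point $w\in X_n$ and a local coordinate $z$ near it, there is thus a unique meromorphic differential $B_n(\cdot,w)$ on $X_n$ whose only pole has principal part $dz/(z-w)^2$ and whose cohomology class lies in $\mathcal L_n$. The second condition says that its periods vanish on the cycles which bound in $M_n$. The object $B_n$ transforms as a differential in $w$, and is constructed without knowing $\rho_X$.

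\begin{theorem}\label{tower}
Identify $\tilde X$ with the domain of discontinuity $\Omega$ of $\rho_X(\Gamma)$. For every $w\in\Omega\cap\CC$, the lift of $B_n(\cdot,w)$ satisfies
\[
B_n(z,w)-\frac{dz}{(z-w)^2}\longrightarrow0
\]
uniformly on compact subsets of $\Omega$.
\end{theorem}

For a quasi-Fuchsian group of a closed surface $S$, this is an explicit formula for simultaneous uniformisation. Let $S_n$ be the covering of $S$ associated with $\Gamma_n$, and choose a symplectic basis of $H_1(S_n)$. Let $\Omega^+$ be the component of $\Omega$ whose quotient has the orientation of $S$, and $\Omega^-$ the other one. Let $\omega_n^\pm$ be the column vector of normalised holomorphic differentials of $\Omega^\pm/\Gamma_n$, and $\tau_n^\pm$ its period matrix, both taken in this basis.

\begin{mcorollary}\label{periods}
For $z\in\Omega^+$ and $w\in\Omega^-$,
\[
\frac{dz\,dw}{(z-w)^2}=\lim_{n\to\infty}2\pi i\ {}^t\omega_n^+(z)\,(\tau_n^--\tau_n^+)^{-1}\,\omega_n^-(w).
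\]
\end{mcorollary}

\section{Proof of Theorem \ref{exact}}

We identify $\Gamma$ with $\rho_X(\Gamma)$ and $\tilde X$ with $\Omega$. We may assume that $g$ is loxodromic, and we write $\ell=\ell_X(g)$. Choose upper half-space coordinates $x=(z,t)$ in which $g$ has repelling fixed point $0$ and attracting fixed point $\infty$. Put
\[
\sigma=\frac{|dx|}{|x|},\qquad f_0=\frac{\log|x|}{\ell},\qquad\alpha=d\arg z.
\]
The metric $\sigma$ and the closed form $\alpha$ are invariant under $g$, and $f_0\circ g=f_0+1$. The torus $\CC^*/\cyc$ has $\sigma$-area $2\pi\ell$. Hence
\begin{equation}\label{energies}
\int_{\Omega/\cyc}|df_0|^2\leq\frac{2\pi}{\ell},\qquad\int_{\Omega/\cyc}|\alpha|^2\leq2\pi\ell.
\end{equation}
We shall show that $f_0$ is a potential, and use $\alpha$ to bound the energy of every other potential from below.

\subsection{Summability}

\begin{lemma}\label{distortion}
There are positive numbers $\delta_\gamma$, $\gamma\in\cosets$, with $\sum\delta_\gamma^2<\infty$ and with the following property. For each compact $K\subset\HH\cup\Omega$ there is $C_K$ such that, on $K$, we have $|\gamma^*df_0|\leq C_K\delta_\gamma$ for all $\gamma$, and $|\gamma^*\alpha|\leq C_K\delta_\gamma$ for all but finitely many $\gamma$. In particular, $f_0|\Omega$ is a $g$-potential.
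\end{lemma}

\begin{proof}
We use the ball model and its Euclidean metric. If $p,q$ are the fixed points of $g$, then $\sigma=|p-q|\,|dx|/(|x-p||x-q|)$, and this expression is natural under M\"obius transformations. Put $\delta_\gamma=|\gamma^{-1}p-\gamma^{-1}q|$, which depends only on the coset $\cyc\gamma$. Then
\[
\gamma^*\sigma=\frac{\delta_\gamma\,|dx|}{|x-\gamma^{-1}p|\,|x-\gamma^{-1}q|}.
\]
Since $\gamma^{-1}p$ and $\gamma^{-1}q$ lie in $\Lambda$, on $K$ we have
\begin{equation}\label{factor}
\tfrac14\delta_\gamma|dx|\leq\gamma^*\sigma\leq\operatorname{dist}(K,\Lambda)^{-2}\delta_\gamma|dx|.
\end{equation}

Take a disc in $\Omega$ whose $\Gamma$-translates are pairwise disjoint. Its translates by coset representatives project to disjoint discs in $\CC^*/\cyc$, which has finite area. By \eqref{factor}, $\sum\delta_\gamma^2<\infty$.

As $|df_0|_\sigma=1/\ell$, the estimate for $df_0$ follows from \eqref{factor}. A compact subset of $\Omega$ lies in the cone over it from the centre of the ball, which is a compact subset of $\HH\cup\Omega$. Integrating along radii, we see that the oscillation of $f_0\circ\gamma$ on that subset is $O(\delta_\gamma)$. Thus $f_0|\Omega$ is a $g$-potential.

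In half-space coordinates, $|\alpha|_\sigma=|x|/|z|$, and $t/|x|$ is the ratio of $\sigma$ to the hyperbolic metric. By \eqref{factor}, this ratio is $O(\delta_\gamma)$ on $\gamma K$. Hence $|\alpha|_\sigma\leq2$ on $\gamma K$ for all but finitely many cosets, which gives the estimate for $\alpha$.
\end{proof}

\subsection{Extension to the interior}
Remove from $(\HH\cup\Omega)/\Gamma$ standard cusp regions whose closures are disjoint and miss the closed geodesic of $g$. What remains is a compact manifold with corners $W$. Let $\tilde W\subset\HH\cup\Omega$ be its preimage, and put $W_g=\tilde W/\cyc$. We give $\tilde W$ and $W_g$ the lift of a Riemannian metric on $W$.

\begin{lemma}\label{extension}
For every $g$-potential $f$, there is a locally Lipschitz function $\hat f$ on $\tilde W$ which agrees with $f$ on $\tilde W\cap\Omega$ and satisfies $\hat f\circ g=\hat f+1$, such that for each compact $K\subset\tilde W$ the Lipschitz constants of $(\hat f\circ\gamma)|K$ are square summable over $\cosets$.
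\end{lemma}

\begin{proof}
A collar of the boundary gives a $\Gamma$-invariant neighbourhood $U$ of $\Omega$ and a smooth equivariant retraction $r\colon U\to\Omega$. Let $\chi$ be a smooth $\Gamma$-invariant function, supported in $U$ and equal to $1$ on $\Omega$. Since $W$ is compact, there is a compactly supported smooth function $\varphi$ with $\sum_{\eta\in\Gamma}\varphi\circ\eta^{-1}=1$ on $\tilde W$. Fix $x_0\in\Omega$ and set
\[
\hat f=\chi\cdot(f\circ r)+(1-\chi)\sum_{\eta\in\Gamma}f(\eta x_0)\,\varphi\circ\eta^{-1}.
\]
The first two properties are clear. The function $\hat f\circ\gamma-f(\gamma x_0)$ is given by the same formula with $f$ replaced by $f\circ\gamma-f(\gamma x_0)$, and only finitely many $\eta$ contribute near $K$. Its Lipschitz constant on $K$ is therefore at most $C[f\circ\gamma]_{K'}$, where the constant $C$ and the compact set $K'\subset\Omega$ do not depend on $\gamma$.
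\end{proof}

\subsection{The period relation}
The next proposition says that a potential pairs with $\alpha$ as though it were defined on the whole torus $\CC^*/\cyc$.

\begin{proposition}\label{period}
For every $g$-potential $f$ of finite energy,
\[
\Bigl|\int_{\Omega/\cyc}df\wedge\alpha\Bigr|=2\pi.
\]
\end{proposition}

\begin{proof}
Let $V\subset\Int W_g$ be a thin closed tube around the projection of the axis of $g$, and put $N=W_g\setminus\Int V$. The closed forms $d\hat f$ and $\alpha$ descend to $N$. By Lemmas \ref{distortion} and \ref{extension}, they are square integrable on $N$, and their restrictions are square integrable on $\partial N$.

Since $N$ is complete, there are compactly supported smooth functions $\chi_k\colon N\to[0,1]$ with $|d\chi_k|\leq1$ which are eventually equal to $1$ on any compact set. Stokes' theorem, which is valid for Lipschitz $\hat f$, gives
\[
\int_{\partial N}\chi_k\,d\hat f\wedge\alpha=\int_Nd\chi_k\wedge d\hat f\wedge\alpha.
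\]
The right-hand side tends to $0$, because $|d\hat f||\alpha|$ is integrable. Hence
\[
\int_{\partial W_g}d\hat f\wedge\alpha=\int_{\partial V}d\hat f\wedge\alpha.
\]
On the torus $\partial V$, the form $d\hat f$ has period $0$ on the meridian and $1$ on a longitude, and $\alpha$ has period $2\pi$ on the meridian. The last integral is therefore $\pm2\pi$. If there are no cusps, then $\partial W_g=\Omega/\cyc$ and we are done.

In general, let $E$ be a lift of a cusp region. Its stabiliser is parabolic, so $E$ embeds in $(\HH\cup\Omega)/\cyc$. Put $\Pi_E=\Fr E\cup(E\cap\Omega)$, oriented as the boundary of $\bar E$. The functions $\hat f$ and $f$ fit together to give a locally Lipschitz function on $\Pi_E$, which we again call $f$. We have
\[
\int_{\Omega/\cyc}df\wedge\alpha-\int_{\partial W_g}d\hat f\wedge\alpha=\sum_{E\bmod\cyc}\ \int_{\Pi_E}df\wedge\alpha,
\]
and all the integrals and the sum converge absolutely.

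In the coordinates of \S\ref{generalities}, $\Pi_E$ is either a horizontal plane or two half-planes joined by a half-cylinder. With the Euclidean path metric it is isometric to $\RR^2$. Both $df$ and $\alpha$ are closed forms on it, and both are square integrable. On $E\cap\Omega$ this follows from the conformal invariance of energy. On $\Fr E$ it holds because the stabiliser of $E$ acts cocompactly, preserving both the Euclidean metric and the metric lifted from $W$.

The Fourier transform of a closed $L^2$ form of degree one on $\RR^2$ is, at almost every $\xi$, a multiple of $\xi$. By Plancherel's theorem, the wedge product of two such forms has integral zero. Thus every term of the sum vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Lemma \ref{distortion} and \eqref{energies} give $\cond_X(g)\leq2\pi/\ell$. For any $g$-potential $f$ of finite energy, Proposition \ref{period}, the Cauchy--Schwarz inequality and \eqref{energies} give
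\[
4\pi^2\leq2\pi\ell\int_{\Omega/\cyc}|df|^2.
\]
Hence $\cond_X(g)=2\pi/\ell$.
\end{proof}

\section{Proofs of Theorems \ref{combinatorial} and \ref{criterion}}

\subsection{Proof of Theorem \ref{combinatorial}}
By Theorem \ref{exact}, it suffices to compare $\cond_X(g)$ with $\cond_T(g)$ for loxodromic $g$. The Dirichlet energies for $X$ and for the equilateral metric differ by a factor of at most $\kappa^4$. In this proof we compute them in the equilateral metric.

Let $u$ be a discrete $g$-potential, and let $f$ be its extension which is affine on each triangle. A compact set meets finitely many triangles, so \eqref{summable} implies that $f$ is a $g$-potential. The energy of $f$ on a triangle is $1/(2\sqrt3)$ times the sum of the squared increments along its three sides. Hence the energy of $f$ is $1/\sqrt3$ times that of $u$, and $\cond_X(g)\leq\kappa^4\cond_T(g)$.

Conversely, let $f$ be a $g$-potential, and let $u(v)$ be the mean of $f$ over the star $\operatorname{St}(v)$ of a vertex $v$. Then $u\circ g=u+1$. Also $|u(\gamma v)-u(\gamma w)|\leq[f\circ\gamma]_K$ for $K=\operatorname{St}(v)\cup\operatorname{St}(w)$, so $u$ is a discrete $g$-potential.

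The stars have boundedly many isometry types, and so satisfy the Poincar\'e inequality with a constant depending only on $\kappa$. For an edge $vw$, we compare both $u(v)$ and $u(w)$ with the mean of $f$ over a triangle containing that edge, and obtain
\[
|u(v)-u(w)|^2\leq C(\kappa)\int_{\operatorname{St}(v)\cup\operatorname{St}(w)}|df|^2.
\]
We sum over the edges modulo $\cyc$. Each triangle is counted a number of times bounded in terms of $\kappa$. Hence $\cond_T(g)\leq C'(\kappa)\cond_X(g)$. \qed

\subsection{Proof of Theorem \ref{criterion}}
The estimate for $D(\rho_{X_n},A)$ is Theorem \ref{Bochi} combined with Theorem \ref{exact}.

If $D(\rho_{X_n},A)$ is bounded along a subsequence, then after conjugation the images of the generators stay in a compact subset of $\PSL_2\CC$. A further subsequence converges, and its limit is discrete and faithful by the theorem of Chuckrow and J{\o}rgensen \cite{Jo}. Conversely, $D(\cdot,A)$ is bounded along a convergent sequence. Thus (1) and (2) are equivalent, and Theorem \ref{combinatorial} shows that (2) and (3) are equivalent.

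The last two assertions follow from Theorems \ref{exact} and \ref{combinatorial}, since translation length is continuous and the limit group has no elliptic elements. \qed

\section{Schottky groups}

\subsection{Comparison with the Cayley graph}
We use the following elementary fact. If each element of $A'$ is a product of at most $k$ elements of $A\cup A^{-1}$, then
\begin{equation}\label{words}
\cond_{A'}(g)\leq k^2|A'|\,\cond_A(g).
\end{equation}
Indeed, each increment $u(\gamma a')-u(\gamma)$ is a sum of at most $k$ increments along $A$-edges. We apply the Cauchy--Schwarz inequality and sum over $\gamma$, noting that right multiplication permutes $\cyc\backslash F$.

\begin{proof}[Proof of the estimate in Theorem \ref{Schottky}]
The systole of $X$ is bounded below in terms of $L$. Otherwise some simple closed geodesic has so wide a collar that the ball of radius $L$ about $x$ either misses the geodesic or lies in the collar. In neither case can $B$ generate $\pi_1(X,x)$.

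By Mumford's compactness theorem, $(X,x)$ is uniformly bi-Lipschitz to a fixed triangulated surface with a base vertex. This gives a $\kappa$-triangulation $T$ of $X$ of a fixed combinatorial type, in which the elements of $B$ are represented by edge loops of bounded length. Here and below, all bounds depend only on $r$ and $L$. In particular there are boundedly many possibilities for $(T,x,B)$ up to homeomorphism, and $|B|$ is bounded.

Choose a maximal tree in $T$. The remaining edges give a generating set $B_0$ of $\pi_1(X,x)$, with image $A_0$ in $F$. By the finiteness just noted, the elements of $B$ and $B_0$ are words of bounded length in each other. So \eqref{words} shows that $\cond_A(g)$ and $\cond_{A_0}(g)$ are comparable.

Since $\tilde T$ is connected, condition \eqref{summable} is automatic for functions of finite energy. A function on $F$ extends to the vertices of $\tilde T$ so as to be constant on each lift of the tree. A function on the vertices restricts to the orbit of the base vertex. Each operation multiplies the energy by at most a bounded factor. Hence $\cond_{A_0}(g)$ is comparable to $\cond_T(g)$, and Theorem \ref{combinatorial} applies.
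\end{proof}

Corollary \ref{monotone} follows from this estimate and \eqref{words}, since $|A'|$ is bounded.

\subsection{Computation of the conductance}
We now prove the last sentence of Theorem \ref{Schottky}. Fix a basis of $F$. Let $N(\gamma)$ be the ball of radius $m$ about $\gamma$ in the Cayley tree, where $m$ is chosen so that $A\subset N(1)$. The quadratic form
\[
q_\gamma(u)=\sum_{a\in A}|u(\gamma a)-u(\gamma)|^2
\]
depends only on $u|N(\gamma)$. Let $s$ be a basis element or the inverse of one. Let $F_s$ be the set of reduced words beginning with $s$, and put $V_s=N(1)\cap N(s)$. For $b\colon V_s\to\RR$, put
\[
Q_s(b)=\inf\Bigl\{\sum_{\gamma\in F_s}q_\gamma(u)\ :\ u|V_s=b\Bigr\}.
\]
This is finite, as we see by extending $b$ by zero, and it is a non-negative quadratic form in $b$.

Balls in a tree are convex. So a variable which occurs both in some $q_\gamma$ with $\gamma\in F_s$ and in some $q_\gamma$ with $\gamma\notin F_s$ belongs to $V_s$. We can therefore minimise over the branches separately. It follows that $Q=(Q_s)$ is a fixed point of the map $\Phi$ defined by
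\[
\Phi(Q)_s(b)=\min\Bigl\{q_s(u)+\sum_{t\neq s^{-1}}Q_t\bigl(u(s\,\cdot)|V_t\bigr)\ :\ u\colon N(s)\to\RR,\ u|V_s=b\Bigr\}.
\]
This map acts on tuples of non-negative quadratic forms in finitely many variables. It preserves order, and it is semi-algebraic over $\mathbb Q$.

The value $\Phi^n(0)_s(b)$ is the minimum obtained by keeping only the words of length at most $n$ in $F_s$. These values increase to $Q_s(b)$. To see this, take minimisers, and pass to a subsequence along which every increment $u(\gamma a)-u(\gamma)$ with $\gamma\in F_s$ converges. The limits are the increments of a function equal to $b$ on $V_s$, because each compatibility condition involves only finitely many increments. Fatou's lemma then bounds the energy of this function by $\lim\Phi^n(0)_s(b)$.

Consequently $Q$ is the least non-negative fixed point of $\Phi$. This is a first-order condition over $\mathbb Q$. By the Tarski--Seidenberg theorem, the coefficients of $Q$ are algebraic and can be computed.

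Finally, $\cond_A(g)$ is the minimum of a quadratic form on the finite-dimensional affine space of functions $u$ on the $m$-neighbourhood of the axis of $g$ with $u\circ g=u+1$. This form is the sum, over one period of the axis, of the forms $q_\gamma$ and of the translates of the $Q_s$ belonging to the branches which leave the axis. So $\cond_A(g)$ is also algebraic and computable. \qed

\section{Proof of Theorem \ref{tower}}

We again identify $\Gamma$ with $\rho_X(\Gamma)$. The plan is to show that a limit of the $B_n$ is closed across the limit set, and so is a meromorphic differential on the sphere.

\subsection{A limiting form}
Let $\chi$ be a smooth function which equals $1$ near $w$ and is supported in a small disc of $\Omega$ with disjoint $\Gamma$-translates. Put $\psi=\chi/(z-w)$. Using this disc, we regard $\psi$ also as a function on $X_n$. Then
\[
\beta_n=B_n(\cdot,w)+d\psi
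\]
is a smooth closed form on $X_n$ whose class lies in $\mathcal L_n$. Its $(0,1)$-part is $\bar\partial\chi/(z-w)$.

Since $\mathcal L_n$ is isotropic and invariant under conjugation, $\int\beta_n\wedge\bar\beta_n=0$. Thus the $(1,0)$-part and the $(0,1)$-part of $\beta_n$ have the same $L^2$ norm, and $\|\beta_n\|$ does not depend on $n$.

Put
\[
\beta_\infty=\frac{dz}{(z-w)^2}+d\psi,
\]
which is a smooth closed form on $\hat\CC$. Any relatively compact open subset of $\Omega$ embeds in $X_n$ for large $n$. On such a set, $\beta_n-\beta_\infty$ is eventually holomorphic, with bounded $L^2$ norm. Hence every subsequence of $\{\beta_n\}$ has a further subsequence converging locally uniformly to a closed form $\beta$ on $\Omega$. By Fatou's lemma, $\beta$ is square integrable. It suffices to prove that $\beta=\beta_\infty$.

\subsection{Square-summable cocycles}
Fix a smooth triangulation of $M$, and lift it to $M_n$ and to $\tilde M=\HH\cup\Omega$. For a cochain $c$, let $\mathcal Wc$ be the restriction of its Whitney form to the boundary. The map $\mathcal W$ takes the coboundary $\delta$ to $d$, and it is bounded from $\ell^2$ to $L^2$ uniformly over all these coverings.

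\begin{lemma}\label{orthogonal}
For every square-summable $1$-cocycle $c$ on $\tilde M$, we have $\int_\Omega\beta\wedge\mathcal Wc=0$.
\end{lemma}

\begin{proof}
Let $\Pi$ and $\Pi_n$ be the orthogonal projections from the square-summable $1$-cochains to the cocycles, on $\tilde M$ and on $M_n$. Let $\mathcal E$ be a set of representatives of the $\Gamma$-orbits of edges, regarded as cochains. If $M$ has $v$ vertices, then the space of $1$-cocycles on $M_n$ has dimension $b_1(M_n)+v[\Gamma:\Gamma_n]-1$. The von Neumann dimension of the image of $\Pi$ is $b_1^{(2)}(M)+v$. Since the coverings are normal, Theorem \ref{Luck} therefore gives
\begin{equation}\label{trace}
\sum_{e\in\mathcal E}\|\Pi_ne\|^2\longrightarrow\sum_{e\in\mathcal E}\|\Pi e\|^2.
\end{equation}

Choose $\lambda>0$ which bounds the norm of $\delta^*\delta$ on the $1$-cochains of all the coverings. Let $J$ and $J_n$ denote $1-\delta^*\delta/\lambda$ on $\tilde M$ and on $M_n$. Then $J^ke$ has finite support and tends to $\Pi e$ as $k\to\infty$. For fixed $k$ and large $n$, it is identified with $J_n^ke$ by the covering map. Since
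\[
\|J_n^ke-\Pi_ne\|^2=\|J_n^ke\|^2-\|\Pi_ne\|^2,
\]
it follows from \eqref{trace} that
\[
\lim_{n\to\infty}\sum_{e\in\mathcal E}\|J_n^ke-\Pi_ne\|^2=\sum_{e\in\mathcal E}\|J^ke-\Pi e\|^2=:\epsilon_k^2,
\]
and $\epsilon_k\to0$.

The class of $\mathcal W\Pi_ne$ lies in $\mathcal L_n$, so $\int_{X_n}\beta_n\wedge\mathcal W\Pi_ne=0$. Hence
\[
\Bigl|\int_{X_n}\beta_n\wedge\mathcal WJ_n^ke\Bigr|\leq C\|J_n^ke-\Pi_ne\|,
\]
with $C$ independent of $n$ and $k$. Letting $n\to\infty$ along the subsequence, we get $|\int_\Omega\beta\wedge\mathcal WJ^ke|\leq C\epsilon_k$. Letting $k\to\infty$, we get $\int_\Omega\beta\wedge\mathcal W\Pi e=0$. Any edge can be included in $\mathcal E$, and the vectors $\Pi e$ span a dense subspace of the square-summable cocycles. This proves the lemma.
\end{proof}

\subsection{Conclusion}
Let $h$ be a smooth function on the sphere, extended smoothly to the closed ball. Let $h_0$ be the $0$-cochain of its values at the vertices of $\tilde M$. Because $\Omega\neq\emptyset$, the Poincar\'e series converges at exponent $2$. That is, the Euclidean norms $\sup_K|\gamma'|$ are square summable over $\Gamma$ for each compact $K\subset\HH\cup\Omega$.

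It follows that $\delta h_0$ is square summable, so $\int_\Omega\beta\wedge d\mathcal Wh_0=0$ by Lemma \ref{orthogonal}. It also follows that $h-\mathcal Wh_0$ and its differential are square integrable for the hyperbolic metric on $\Omega$. This metric is complete, so $h-\mathcal Wh_0$ is a limit of compactly supported functions in the Sobolev norm. As $\beta$ is closed and square integrable, $\int_\Omega\beta\wedge d(h-\mathcal Wh_0)=0$. Adding the two equalities, we obtain
\[
\int_\Omega\beta\wedge dh=0.
\]
Thus $\beta$, extended by zero over $\Lambda$, is closed on $\hat\CC$ in the sense of distributions. Then $\beta-\beta_\infty$ is a closed $L^2$ form of type $(1,0)$ on the sphere. It is holomorphic by Weyl's lemma, and hence is zero. This proves Theorem \ref{tower}. \qed

\begin{proof}[Proof of Corollary \ref{periods}]
A class lies in $\mathcal L_n$ exactly when it has the same periods on the two copies of $S_n$. For $w\in\Omega^-$, let $\eta$ be the differential on $\Omega^-/\Gamma_n$ with principal part $dz/(z-w)^2$ and vanishing $a$-periods. By the bilinear relations, its vector of $b$-periods is $-2\pi i\,\omega_n^-(w)$, where the sign comes from the reversed orientation.

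Equality of the $a$-periods shows that, for some vector $c$, the differential $B_n(\cdot,w)$ equals ${}^tc\,\omega_n^+$ on one copy and $\eta+{}^tc\,\omega_n^-$ on the other. Equality of the $b$-periods gives $\tau_n^+c=\tau_n^-c-2\pi i\,\omega_n^-(w)$. The imaginary part of $\tau_n^--\tau_n^+$ is negative definite, so we can solve for $c$. The formula now follows from Theorem \ref{tower}.
\end{proof}

\end{document}
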